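# Quasi-periodic standing water waves in three dimensions over an uneven bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth quasi-periodic standing waves, with any number of frequencies, for the pure gravity water wave equations in a tank with a bottom of general shape. They exist for almost every bottom, bifurcate from any finite set of sloshing modes, and have actions in a set of upper density one at the origin. The problem is autonomous and quasi-linear, the space dimension is arbitrary, and no momentum is conserved. The proof imposes no condition on the differences of the normal frequencies.

## 1. Introduction

This paper concerns finite dimensional invariant tori for a perfect irrotational fluid oscillating under gravity. With $g=1$, the Zakharov–Craig–Sulem equations are

$$
\partial_t\eta=G(\eta,b)\psi,\qquad 
\partial_t\psi+\eta+\tfrac12|\nabla\psi|^2-\frac{(G(\eta,b)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=\text{const}. \tag{1.1}
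$$

The fluid occupies $\{-b(x)<y<\eta(t,x)\}$, the function $\psi$ is the trace of the velocity potential, and $G(\eta,b)$ is the Dirichlet–Neumann operator. The horizontal variable $x$ has $d\ge1$ components. The physical case is $d=2$.

Corsi, Feola and Procesi [CFP] split the construction of invariant tori into two questions: whether the iteration converges, and whether any parameter survives it. They answer the first in great generality and leave the second to each application. The second question is hardest for quasi-linear equations in more than one space dimension, and (1.1) is the classical example.

For $d=1$ and a flat or infinitely deep bottom the theory is well developed. Periodic standing waves were constructed in [PT, IPT, AB], quasi-periodic standing waves in [BM, BBHM], and quasi-periodic traveling waves in [BFM, FG].

For $d=2$, Iooss and Plotnikov [IP] found steady doubly periodic gravity waves. The closest result to ours is that of Feola, Montalto and Terracina [FMT], who construct quasi-periodic *traveling* waves over a flat bottom. Their proof uses conservation of momentum to reduce the linearized operator to a Fourier multiplier. The solutions of quasi-linear Schrödinger equations in [YY] have at most $d$ frequencies. Three-dimensional standing waves have been studied by formal expansions and numerically [VK, RW]. We know of no construction of quasi-periodic ones, and of no KAM theorem for (1.1) over an uneven bottom, even for $d=1$.

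Our result can be summarized as follows. The precise statements are Theorems 2.3 and 4.2.

**Theorem.** *Take a rectangular tank whose sides $L_i$ have rationally independent $L_i^{-2}$. Take any smooth bottom, and add to it an arbitrarily small smooth random Fourier series. Almost surely, for every finite set of linear sloshing modes, (1.1) has $C^\infty$ quasi-periodic standing waves close to superpositions of these modes. Their actions form a set of upper density one at the origin.*

Let us describe the obstacle. The dispersion is sublinear, so the linearized equation can be averaged in time up to a smoothing remainder. Without conservation of momentum, the averaged operator $A$ has variable coefficients in its principal symbol. Its eigenvalues have no known expansion, and they may move with the parameters at a speed proportional to their size. A divisor $\omega\cdot\ell+\lambda-\lambda'$ with $|\ell|\ll\lambda$ therefore has no transversality, and the usual second Mel'nikov conditions are unavailable.

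We keep these resonances. At each step only a few modes are active, because the remainder is smoothing. The Diophantine condition on $\omega$ then forbids cycles of resonances among them, and a unitary gauge makes all resonant terms constant. The only divisors that require excluding parameters are $\omega\cdot\ell+\lambda$ and $\omega\cdot\ell+\lambda+\lambda'$. These are small only when $\lambda,\lambda'\lesssim|\ell|$, where transversality holds. The gauges do not converge, but each one gives an inverse at a finite scale, and this suffices for a Newton scheme.

Several ingredients have well known origins.

- The averaging follows [BBHM, Mo, BGMR].
- The removal of resonances by a gauge is due to Moser–Pöschel [MP] and Eliasson [El], in fixed finite dimension.
- The decoupling of the tangential directions follows [Ze, BB].
- The good unknown is that of [La].
- Existence without conditions on differences of frequencies is the theme of the multiscale method [Bo, BCP], developed for semilinear equations.

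*Description of the paper.* Section 2 contains the main theorem and a Lagrangian formulation of the problem. In Section 3 we invert the linearized operator. In Section 4 we check the hypotheses for almost every bottom. Section 5 contains the iteration. The appendices recall some pseudo-differential calculus and show that the inverse may be taken tame.

## 2. Functional setting and main result

### 2.1 Sloshing modes

Let $\mathbb T^d=\prod_i\mathbb R/2L_i\mathbb Z$. We call a function *even in $x$* if it is even in each $x_i$. Even solutions of (1.1) describe the motion in the tank $\prod_i[0,L_i]$ with vertical walls. A *bottom* is a positive even function $b\in C^\infty(\mathbb T^d)$.

On even functions, $G(0,b)$ has an orthonormal basis of real eigenfunctions $e_j$. We write its eigenvalues as $\Omega_j^2$, with $0=\Omega_0<\Omega_1\le\Omega_2\le\cdots$.

Fix a set $\mathcal S$ of $\nu$ positive integers and put $\bar\omega=(\Omega_j)_{j\in\mathcal S}$. For $I\in(0,\infty)^\nu$ and $\varphi\in\mathbb T^\nu$ let

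$$
\eta_I=\sum_{j\in\mathcal S}\sqrt{2\Omega_jI_j}\,\cos\varphi_j\,e_j,\qquad 
\psi_I=-\sum_{j\in\mathcal S}\sqrt{2I_j/\Omega_j}\,\sin\varphi_j\,e_j .
$$

With $\varphi=\bar\omega t$, this solves the linearization of (1.1) at rest.

We write $\langle\cdot\rangle$ for the mean in $\varphi$ and $\partial_\omega=\omega\cdot\partial_\varphi$. We write $\omega\in DC_\gamma$ if $|\omega\cdot\ell|\ge\gamma|\ell|^{-\nu}$ for all $\ell\in\mathbb Z^\nu\setminus\{0\}$. In that case $\partial_\omega^{-1}$ denotes the inverse on functions of zero mean, extended by zero on the mean.

**Definition 2.1 (KAM waves).** A *KAM wave with actions $I$* is a solution $(\eta,\psi)(\omega t,x)$ of (1.1), with $\omega\in\bigcup_{\gamma>0}DC_\gamma$, such that:

- $\eta,\psi\in C^\infty(\mathbb T^\nu\times\mathbb T^d)$ are even in $x$, $\eta$ is even in $\varphi$, and $\psi$ is odd in $\varphi$;
- $\int\eta\,dx=0$ and $\langle\int\psi\,\partial_{\varphi_j}\eta\,dx\rangle=I_j$ for $j\in\mathcal S$;
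- $\|(\eta,\psi)-(\eta_I,\psi_I)\|_{C^1}\le|I|^{3/4}$ and $|\omega-\bar\omega|\le|I|^{1/4}$.

### 2.2 Main result

Let $b_\xi$ be a smooth family of bottoms, with $\xi$ near $\xi_0\in\mathbb R^\nu$.

**Hypothesis 2.2.** At $\xi=\xi_0$:

- **(H1)** the eigenvalues $\Omega_j^2$, $j\in\mathcal S$, are simple;
- **(H2)** $\partial_\xi\bar\omega$ is invertible;
- **(H3)** $\bar\omega\cdot\ell+\Omega_i\ne0$ and $\bar\omega\cdot\ell+\Omega_i+\Omega_j\neq0$ for all $\ell\in\mathbb Z^\nu$ and all $i,j\ge1$ outside $\mathcal S$.

The bottom $b_{\xi_0}$ may be far from flat, and the other eigenvalues may be multiple.

**Theorem 2.3 (Standing waves).** *Assume Hypothesis 2.2. There is a neighbourhood $\mathcal O_0$ of $\xi_0$ with the following property. For every compact $\mathcal J\subset(0,\infty)^\nu$ there are Borel sets $\mathcal O_\infty(\varepsilon,I)\subset\mathcal O_0$, $I\in\mathcal J$, such that*

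$$
\lim_{\varepsilon\to0}\ \sup_{I\in\mathcal J}\,|\mathcal O_0\setminus\mathcal O_\infty(\varepsilon,I)|=0,
$$

*and for each $\xi\in\mathcal O_\infty(\varepsilon,I)$ the bottom $b_\xi$ carries a KAM wave with actions $\varepsilon^2I$. In every $C^r$ norm this wave differs from $\varepsilon(\eta_I,\psi_I)$ by $O(\varepsilon^{2-o(1)})$.*

The proof is given in Section 5. By (H2) we may choose the parameters so that $\bar\omega(\xi)=\xi$, and we take for $\mathcal O_0$ a small closed cube. We relabel the modes so that $\mathcal S=\{1,\dots,\nu\}$.

By compactness it is enough to let $\varepsilon\to0$ along a sequence on which $I$ converges in $\mathcal J$. All limits below are taken along such a sequence, and we omit $I$ from the notation.

### 2.3 The Lagrangian functional

We parametrize the surface by its particles:
$$\mathbf X(\varphi,x)=(x,0)+\varepsilon Y(\varphi,x).$$
Let $\mathbf e$ be the vertical unit vector. Define the upward normal $\mathbf n$ by $\mathbf n\cdot V=\det(\partial_{x_1}\mathbf X,\dots,\partial_{x_d}\mathbf X,V)$.

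Given a function $\phi(\varphi,x)$, let $\Phi$ be harmonic in the fluid, with zero normal derivative on the bottom and $\Phi\circ\mathbf X=\phi$. Put $U=(\nabla\Phi)\circ\mathbf X$. The unknown is $w=(v,\omega_0,\omega)$, with $v=(Y,\phi)$ and $\omega_0\in\mathbb R$. Set

$$
\begin{aligned}
\mathcal F_1&=\partial_\omega Y-U,&
\mathcal F_2&=\partial_\omega\phi-\tfrac\varepsilon2|U|^2+Y\cdot\mathbf e+\omega_0,\\
\mathcal I_0&=-\Big\langle\int (Y\cdot\mathbf e)(\mathbf n\cdot\mathbf e)\,dx\Big\rangle,&
\mathcal I_j&=\Big\langle\int\phi\;\mathbf n\cdot\partial_{\varphi_j}Y\,dx\Big\rangle ,
\end{aligned}
$$

and let $\mathcal F(w,\xi)=(\mathcal F_1,\mathcal F_2,\mathcal I_0,\mathcal I_1-I_1,\dots,\mathcal I_\nu-I_\nu)$.

We call $w$ *symmetric* if $Y$ is even in $\varphi$, $\phi$ is odd in $\varphi$, and $v$ is equivariant under the reflections $x_i\mapsto-x_i$. Then $\mathcal F_1$ is odd in $\varphi$, $\mathcal F_2$ is even in $\varphi$, and both are equivariant. These properties define the symmetric target space.

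Let $\eta,\psi$ be the Eulerian elevation and surface potential determined by $\mathbf X$ and $\varepsilon\phi$. The equations $\mathcal F_1=\mathcal F_2=0$ are the kinematic condition and Bernoulli's law, so they imply (1.1). Moreover

$$
\varepsilon\mathcal I_0=-\Big\langle\int\eta\,dx\Big\rangle,\qquad 
\varepsilon^2\mathcal I_j=\Big\langle\int\psi\,\partial_{\varphi_j}\eta\,dx\Big\rangle, \tag{2.1}
$$

and $\int\eta\,dx$ is conserved by (1.1).

For $\varepsilon=0$, a zero $w^0(\xi)$ of $\mathcal F$ is given by

$$
Y^0=\sum_j\sqrt{2\Omega_jI_j}\,\cos\varphi_j\,(\Omega_j^{-2}\nabla e_j,\,e_j),\qquad \phi^0=\psi_I,\qquad \omega_0=0,\qquad\omega=\xi .
$$

We regard the finite dimensional components as constant functions. We write $\|\cdot\|_r$ for the norm of $H^r(\mathbb T^\nu\times\mathbb T^d)$, and put $\mathcal Y=C^{d+4}$.

For small $\varepsilon$ and $w$ in a bounded subset of $\mathcal Y$, the map $(w,b,\varepsilon)\mapsto\mathcal F\in L^2$ is analytic, with bounded derivatives of each order (Appendix A). It commutes with translations in $(\varphi,x)$, provided $b$ is translated too. In particular $\|\mathcal F(w^0)\|_0\le C\varepsilon$.

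### 2.4 Tame approximate inverses

Let $(\ell,k)$ be the Fourier variables, and let $\Pi_K$ be the projection on $|(\ell,k)|\le K$. Given $N\ge1$, let $\Lambda$ be the multiplier $1+\lfloor|(\ell,k)|/N\rfloor$, and put $\|f\|_{s,N}=\|\Lambda^sf\|_0$.

**Definition 2.4 (Good points).** Fix $\mu$ and a sequence $(C_s)$. A pair $(w,\xi)$ is *$N$-good* if there is a linear map $T$ between the symmetric spaces such that

$$
\|Tf\|_{s,N}\le C_sN^\mu\|f\|_{s,N}\quad\text{for all }s\in\mathbb N, \tag{2.2}
$$
$$
\|(\mathcal F'(w,\xi)T-1)f\|_0\le N^{-1}\|f\|_0\quad\text{if }f=\Pi_{N^{5/4}}f. \tag{2.3}
$$

Here $\mathcal F'$ is the differential in $w$.

**Proposition 2.5 (Inversion).** *There are $\mu$, $\mu_1$ and $(C_s)$, depending only on $\mathcal S$ and the family $b_\xi$, with the following property. Let $w^\varepsilon$ be symmetric, with $w^\varepsilon\to w^0$ in $C^\infty(\mathcal O_0\times\mathbb T^\nu\times\mathbb T^d)$, and let $\gamma>0$. For small $\varepsilon$ there is a set $\mathcal O^\varepsilon\subset\mathcal O_0$, with $|\mathcal O_0\setminus\mathcal O^\varepsilon|\le C\gamma$, on which $\omega^\varepsilon\in DC_\gamma$. If*

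$$
\xi\in\mathcal O^\varepsilon,\qquad N\ge N_\gamma,\qquad \|\mathcal F(w^\varepsilon(\xi),\xi)\|_0\le N^{-\mu_1},
$$

*then $(w^\varepsilon(\xi),\xi)$ is $N$-good, even with $N^{-2}$ in (2.3). The threshold $N_\gamma$ does not depend on $\varepsilon$.*

The family $w^\varepsilon$ need not consist of solutions. We shall apply the proposition only once, to the limit of the Newton scheme.

## 3. Triangular decomposition and Mel'nikov conditions

In this section we prove Proposition 2.5, writing $w=w^\varepsilon$.

We denote by $OPS^m$ the Fréchet space of smooth families, in $(\xi,\varphi)$, of pseudo-differential operators of order $m$ on $\mathbb T^d$. All our operators commute with the reflections. The letter $c$ denotes exponents that depend only on $\nu$ and $d$.

### 3.1 The triangular form

For a variation $\hat v=(\hat Y,\hat\phi)$, define $\Xi\hat v=(q,p,u)$ by

$$
\hat Y=q\,\frac{\mathbf n}{|\mathbf n|^2}+\sum_iu_i\,\partial_{x_i}\mathbf X,\qquad p=\hat\phi-\varepsilon U\cdot\hat Y .
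$$

Let $\hat\Phi$ be the harmonic extension of $p$, and set

$$
\mathcal Gp=\mathbf n\cdot(\nabla\hat\Phi)\circ\mathbf X,\qquad 
\mathfrak a=\frac{(\mathbf e+\varepsilon\partial_\omega U)\cdot\mathbf n}{|\mathbf n|^2},\qquad
\mathcal L(q,p)=(\partial_\omega q-\mathcal Gp,\ \partial_\omega p+\mathfrak aq).
$$

By Green's formula, $\mathcal G$ is self-adjoint and non-negative in $L^2(dx)$, and its kernel consists of the constants. For the form $\mathbf s((q,p),(q',p'))=\int(pq'-qp')\,dx$ we therefore have

$$
\partial_\omega\mathbf s(\zeta,\zeta')=\mathbf s(\mathcal L\zeta,\zeta')+\mathbf s(\zeta,\mathcal L\zeta'). \tag{3.1}
$$

For $0\le j\le\nu$ write $\Xi\,\partial_{\omega_j}(\mathcal F_1,\mathcal F_2)=(\zeta_j,u^j)$. Thus $\zeta_0=(0,1)$, and $(\zeta_j,u^j)=\Xi\,\partial_{\varphi_j}v$ for $j\ge1$. The first component of $\zeta_j$ is odd in $\varphi$ and the second is even.

We write $O(\mathcal F)$ for a function whose $H^r$ norm is at most $C_r\|\mathcal F\|_{r+c}$, for every $r$.

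**Lemma 3.1.**

*(i) We have*
$$\Xi\,\partial_v(\mathcal F_1,\mathcal F_2)\,\Xi^{-1}(q,p,u)=\big(\mathcal L(q,p),\ \partial_\omega u-\mathcal K(q,p)\big)+O(\mathcal F)\,(q,p,u).$$
*Here $\mathcal K$ is a first order differential operator in $x$, and $\mathcal K(q,p)$ is odd in $\varphi$ if $q$ is even and $p$ is odd.*

*(ii) $\partial_v\mathcal I_j[\hat v]=\langle\mathbf s((q,p),\zeta_j)\rangle$ for $0\le j\le\nu$.*

*(iii) $\mathcal L\zeta_j=O(\mathcal F)$. If $\omega\in DC_\gamma$, then $\mathbf s(\zeta_i,\zeta_j)=O(\mathcal F)$.*

*Proof.* (i) Varying $\Phi\circ\mathbf X=\phi$ shows that $\hat\Phi$ is the variation of $\Phi$. Let $\mathsf Q=\varepsilon(\nabla^2\Phi)\circ\mathbf X$, which is trace free. The variations of $\mathcal F_1$ and $\mathcal F_2$ satisfy

$$
\hat{\mathcal F}_1=(\partial_\omega-\mathsf Q)\hat Y-(\nabla\hat\Phi)\circ\mathbf X,\qquad
\hat{\mathcal F}_2-\varepsilon U\cdot\hat{\mathcal F}_1=\partial_\omega p+(\mathbf e+\varepsilon\partial_\omega U)\cdot\hat Y. \tag{3.2}
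$$

Differentiate $\mathcal F_1$ and $\mathcal F_2$ in $x_i$, and use $\partial_{x_i}\phi=U\cdot\partial_{x_i}\mathbf X$. This gives

$$
(\partial_\omega-\mathsf Q)\partial_{x_i}\mathbf X=\varepsilon\partial_{x_i}\mathcal F_1,\qquad
(\mathbf e+\varepsilon\partial_\omega U)\cdot\partial_{x_i}\mathbf X=\varepsilon\partial_{x_i}\mathcal F_2-\varepsilon^2U\cdot\partial_{x_i}\mathcal F_1. \tag{3.3}
$$

Apply $\partial_\omega$ to $q=\det(\partial_{x_1}\mathbf X,\dots,\partial_{x_d}\mathbf X,\hat Y)$. Since $\operatorname{tr}\mathsf Q=0$, the first identities in (3.2) and (3.3) give
$$\partial_\omega q=\mathcal Gp+\mathbf n\cdot\hat{\mathcal F}_1+O(\mathcal F)\hat Y.$$
This is the first row of the claim. The second identities give the second row.

For the third row, insert the decomposition of $\hat Y$ into $\hat{\mathcal F}_1$ and take tangential components. By (3.3), $u$ contributes $\partial_\omega u+O(\mathcal F)u$. The term in $\partial_\omega q$ is normal and does not contribute. Finally $\partial_{x_i}\mathbf X\cdot(\nabla\hat\Phi)\circ\mathbf X=\partial_{x_i}p$. The parity of $\mathcal K$ follows because $\mathbf X$ is even and $\mathsf Q$ is odd.

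(ii) Let $\varepsilon\hat\eta$ and $\varepsilon\hat\psi$ be the Eulerian variations. Along the parametrization we have $q=(\mathbf n\cdot\mathbf e)\hat\eta$ and $p=\hat\psi-\varepsilon(U\cdot\mathbf e)\hat\eta$, and $\mathbf n\cdot\mathbf e$ is the Jacobian of the horizontal map. Now vary (2.1) and integrate by parts in $\varphi_j$.

(iii) Clearly $\mathcal L\zeta_0=0$. For $j\ge1$, apply (i) to $\hat v=\partial_{\varphi_j}v$, for which $\hat{\mathcal F}_i=\partial_{\varphi_j}\mathcal F_i$. The function $\mathbf s(\zeta_i,\zeta_j)$ is odd in $\varphi$, and (3.1) shows that its $\partial_\omega$-derivative is $O(\mathcal F)$. ∎

**Complex coordinates.** Let $\mathsf m$ be the mean in $x$, and put

$$
\mathsf C=\mathfrak a^{1/2}(\mathcal G+\mathsf m)\mathfrak a^{1/2},\qquad \Sigma=\mathfrak a^{-1/2}\mathsf C^{1/4},\qquad z=\Sigma^{-1}q+i\Sigma^*p .
$$

Then $\Sigma^*\mathfrak a\Sigma=\Sigma^{-1}(\mathcal G+\mathsf m)(\Sigma^*)^{-1}=\mathsf C^{1/2}$. The form $\mathbf s$ becomes $\operatorname{Im}(z,z')$, where $(z,z')=\int z\bar z'\,dx$.

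We call a real-linear operator *symmetric* if it is symmetric for $\operatorname{Re}(\cdot,\cdot)$. In the new coordinates $\mathcal L=\partial_\omega+iH$ with $H$ symmetric. The difference $H-\mathsf C^{1/2}$ has order $0$. It is built from $\Sigma^{-1}\partial_\omega\Sigma$, which tends to zero, and from the rank one term coming from $\mathsf m$.

Let $z_j$ correspond to $\zeta_j$. As $\varepsilon\to0$, $z_0$ tends to a non-zero constant, and $z_j$ tends to a non-zero multiple of $e^{-i\varphi_j}e_j$. Let $\mathcal P(\varphi)$ be the orthogonal projection on the complex span of $z_0,\dots,z_\nu$. It tends to the constant projection $\mathcal P^0$ on the span of $e_0,\dots,e_\nu$.

Choose $\Omega_*>0$ outside a countable set, so that (H3) remains true when $\Omega_*$ is added to the normal frequencies. Define

$$
\tilde{\mathcal L}=\mathcal P^\perp\mathcal L\mathcal P^\perp+\mathcal P(\partial_\omega+i\Omega_*)\mathcal P=\partial_\omega+i\tilde H .
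$$

The operator $\tilde H=\mathcal P^\perp H\mathcal P^\perp+\Omega_*\mathcal P-i[\mathcal P,\partial_\omega\mathcal P]$ is symmetric. Write $\tilde H=H^++H^-\mathsf c$, where $\mathsf c$ is complex conjugation and $H^\pm$ are complex-linear. By Appendix A,

$$
H^+\to A^0:=(1-\mathcal P^0)\,G(0,b_\xi)^{1/2}+\Omega_*\mathcal P^0\ \text{ in }OPS^{1/2},\qquad H^-\to0\ \text{ in }OPS^0 . \tag{3.4}
$$

The operator $A^0$ is real and positive. Moreover $A^0-|D|^{1/2}$ is smoothing, so $\partial_\xi A^0$ is bounded.

### 3.2 Averaging

**Lemma 3.2.** *Fix $\gamma>0$ and $M\in\mathbb N$. For small $\varepsilon$ there are:*

- *a self-adjoint $A(\xi)\in OPS^{1/2}$, independent of $\varphi$;*
- *a symmetric $R(\xi,\varphi)$;*
- *a map $\Psi=\Psi_1e^X\Psi_2$, where $\Psi_1^{\pm1},\Psi_2^{\pm1}$ are real-linear of order $0$ and $X\in OPS^{1/2}$ is skew-adjoint;*

*such that*

$$
\Psi^{-1}\tilde{\mathcal L}\Psi=\partial_\omega+iA+iR\qquad\text{whenever }\omega(\xi)\in DC_\gamma .
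$$

*As $\varepsilon\to0$, we have $A\to A^0$, $X\to0$ and $\Psi_i^{\pm1}\to1$ in their classes. Also $\partial^\alpha_{\xi,\varphi}R\to0$ uniformly in $\mathcal B(H^{-M}_x,H^M_x)$, for $|\alpha|\le M$.*

*Proof.* **The antilinear part.** Suppose $H^-\in OPS^m$ with $m\le0$. Put

$$
W=(H^++\overline{H^+})^{-1},\qquad Z=\tfrac i2(WH^-+H^-W),\qquad X_1=iZ\mathsf c .
$$

The operator $Z$ has order $m-\frac12$ and equals its transpose. Hence $e^{X_1}$ is symplectic. We have

$$
[iH^+,X_1]=-(H^+Z+Z\overline{H^+})\mathsf c=-iH^-\mathsf c\quad\text{modulo order }m-1 .
$$

Conjugate by $e^{X_1}$. The remaining antilinear terms are $\partial_\omega X_1$ and terms of order at most $3m-1$, so the new $H^-$ has order $m-\frac12$. The operator $H^+$ changes by a term of order $-\frac12$, and (3.4) is preserved. We repeat this step until the order of $H^-$ is below $-4M$. This defines $\Psi_1$.

**The linear part.** Suppose $H^+=A+W$, where $A$ is independent of $\varphi$, $\langle W\rangle=0$, and $W\to0$ in $OPS^m$ with $m\le\frac12$. Let $X_2=-i\partial_\omega^{-1}W$.

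To define $X_2$ for all $\xi$, we use here the multiplier
$$\frac{1-\chi(\gamma^{-1}|\ell|^\nu\,\omega\cdot\ell)}{i\,\omega\cdot\ell},$$
where $\chi\in C_0^\infty(-1,1)$ is even and equals $1$ near $0$. It acts continuously on $OPS^m$.

If $\omega\in DC_\gamma$, conjugation by $e^{X_2}$ replaces $H^+$ by

$$
e^{-X_2}H^+e^{X_2}-\int_0^1e^{-tX_2}We^{tX_2}\,dt .
$$

We take this as the new $H^+$ for every $\xi$. By (A3), it differs from $A$ by an operator which tends to zero in $OPS^{m-1/2}$. We add the mean of the difference to $A$ and repeat, until the order of $W$ is below $-4M$.

The first step gives $e^X$. The later steps have $m\le0$ and give $\Psi_2$. The remainder $R$ is the sum of the last $W$ and the conjugate of $H^-\mathsf c$. Its bounds follow because each derivative of $e^{\pm X}$ loses half a space derivative. ∎

### 3.3 Almost reducibility

We now restrict to even functions. For small $\varepsilon$, the operator $A$ is positive and elliptic, and it has at most $CE^{2d}$ eigenvalues below $E$. Moreover

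$$
\|(\partial_\xi A)f\|\le C_0\|f\|+o(1)\|Af\|,\qquad \partial_\xi\omega=\mathrm{Id}+o(1). \tag{3.5}
$$

Fix a large integer $P$ and put $S=12P$. Set

$$
K_n=K_0^{(3/2)^n},\qquad E_n=K_n^{c_0},\qquad \theta_n=K_n^{-c_2},\qquad c_1=3(\nu+3).
$$

The exponent $c_0$ is small and $c_2$ is large. Both depend only on $\nu$ and $d$.

For a family $Q=Q^++Q^-\mathsf c$ of bounded operators, defined for $\xi$ in a cube, put

$$
|Q|_n=\sum_{\pm}\sum_{\ell\in\mathbb Z^\nu}(1+|\ell|/K_n)^S\,\|\hat Q^\pm(\ell)\|_{C^1_\xi}.
$$

This norm is submultiplicative.

**Lemma 3.3.** *Let $\mathcal O_0$ be small and $P\ge P(\nu,d)$. Given $\gamma$, take successively $M$ large, $K_0$ large and $\varepsilon$ small. There is a set $\mathcal O^\varepsilon$, with $|\mathcal O_0\setminus\mathcal O^\varepsilon|\le C\gamma$, on which $\omega\in DC_\gamma$. Each of its points lies, for every $n\ge1$, in a cube on which the following objects are defined:*

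- *a spectral projection $\mathsf E_n$ of $A$ on an interval $[0,E]$, with $E_n\le E\le2E_n$;*
- *a symplectic $\mathcal U_n(\varphi)$, a symmetric $R_n(\varphi)$, and a self-adjoint $B_n$ independent of $\varphi$.*

*The operators $\mathcal U_n-1$, $R_n$ and $B_n$ have the form $\mathsf E_n(\cdot)\mathsf E_n$. With $A_n=A+B_n$,*

$$
\mathcal U_n^{-1}(\partial_\omega+iA+i\mathsf E_nR\mathsf E_n)\,\mathcal U_n=\partial_\omega+iA_n+iR_n, \tag{3.6}
$$
$$
\|B_n\|\le K_n,\qquad \|\partial_\xi B_n\|\le K_n^{c_1},\qquad |\mathcal U_n^{\pm1}|_n\le K_n^{c},\qquad |R_n|_n\le K_n^{-3P}. \tag{3.7}
$$

*For all eigenvalues $\lambda,\lambda'$ of $A_n$ and all $|\ell|\le K_n^{2c_1}$, the following Mel'nikov conditions hold:*

$$
|\omega\cdot\ell+\lambda|\ge\theta_n,\qquad|\omega\cdot\ell+\lambda+\lambda'|\ge\theta_n. \tag{3.8}
$$

*The exponent $c$ does not depend on $P$.*

*Proof.* We start from $\mathsf E_0=B_0=R_0=0$ and $\mathcal U_0=1$, on the single cube $\mathcal O_0$ of generation $-1$. Inductively, the objects of index $n$ are defined on cubes of generation $n-1$. On these cubes we also require:

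$$
\text{(3.8) holds with }2\theta_n\text{ in place of }\theta_n\text{ for }|\ell|\le\ell_n. \tag{3.9}
$$

Here $\ell_n=\frac12K_{n-1}^{2c_1}$ for $n\ge1$, and $\ell_0$ is a constant, large in terms of $C_0$.

For $n=0$, only finitely many divisors with $|\ell|\le\ell_0$ can be small. By (H3) and the choice of $\Omega_*$, they stay away from zero if $\mathcal O_0$ and $\varepsilon$ are small. This fixes $\mathcal O_0$ and gives (3.9).

**Step 1: selection of the parameters.** Order the eigenvalues $\lambda_j(\xi)$ of $A_n$ increasingly. They are Lipschitz and bounded below by $-K_n$. By (3.5) and (3.7),

$$
|\nabla_\xi\lambda_j|\le C_0+K_n^{c_1}+o(1)(|\lambda_j|+K_n).
$$

For $n=0$ the terms containing $K_n$ are absent, and the eigenvalues are positive.

Let $\ell_n<|\ell|\le K_n^{2c_1}$. Wherever a divisor in (3.8) has modulus at most $1$, the eigenvalues in it are $O(|\ell|)$. Their gradients are then much smaller than $|\ell|$, because $\ell_n\gg K_n^{c_1}$ for $n\geq1$ and $\ell_0\gg C_0$. So in this region the divisor is monotone along one coordinate direction, with slope at least $|\ell|/(2\sqrt\nu)$.

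At most $CK_n^{2c_1(\nu+4d)}$ divisors can be small. Let $r_{n-1}$ be the side of the cube. Then (3.8), with $2\theta_n$, fails on a subset of relative measure at most

$$
CK_n^{2c_1(\nu+4d)}\,\theta_n/r_{n-1}. \tag{3.10}
$$

Divide the cube into equal subcubes whose side $r_n$ is comparable to $\theta_nK_n^{-2c_1-1}$. Keep those which contain a point $\xi_*$ where $\omega\in DC_\gamma$ and (3.8) holds with $2\theta_n$. These are the cubes of generation $n$. Small divisors have gradient $O(K_n^{2c_1})$, so (3.8) holds throughout each of them.

Since $\theta_n=\theta_{n-1}^{3/2}$, a large $c_2$ makes (3.10) at most $K_n^{-1}$. Let $\mathcal O^\varepsilon$ be the set of points with $\omega\in DC_\gamma$ which lie in a cube of every generation. Its complement has measure at most $C\gamma+C\sum_nK_n^{-1}\le C\gamma$.

**Step 2: the new modes.** Fix a cube of generation $n$. Write $K=K_n$ and $K_+=K_{n+1}$.

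The spectrum of $A(\xi_*)$ has a gap of length at least $E_{n+1}^{1-2d}/C$ in $[E_{n+1},2E_{n+1}]$. This gap persists on the cube and defines $\mathsf E=\mathsf E_{n+1}$.

By the Riesz formula, the $C^1_\xi$ norms of $\mathsf E$, $A\mathsf E$ and $A^{-1}\mathsf E^\perp$ are bounded by a power of $E_{n+1}$ that depends only on $d$. We choose $c_0\le\frac12$ so small that these norms, and the rank $\mathsf d$ of $\mathsf E$, are at most $K^{1/10}$.

For $n\ge1$, the identity $\mathsf E_n^\perp R=(A^{-1}\mathsf E_n^\perp)^MA^MR$ gives $|\mathsf E_n^\perp R|_n\le CE_n^{c-M}$. The same bound holds for $R\mathsf E_n^\perp$. Hence, for large $M$,

$$
\mathcal U_n^{-1}(\partial_\omega+iA+i\mathsf ER\mathsf E)\,\mathcal U_n=\partial_\omega+iA_n+iQ,\qquad |Q|_n\le2K^{-3P},
$$

where $Q=\mathsf EQ\mathsf E$ is symmetric. For $n=0$ the same bound holds because $R\to0$.

**Step 3: resonances form no cycles.** Let $\lambda_1,\dots,\lambda_{\mathsf d}$ be the eigenvalues of $A_n(\xi_*)$ on the range of $\mathsf E$. Put $\delta=K_+^{-\nu-1}$. Draw an edge $i\to j$ with label $\ell$ whenever

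$$
|\ell|\le K^{5/4},\qquad|\omega(\xi_*)\cdot\ell+\lambda_i-\lambda_j|\le\delta .
$$

Consider a closed walk with at most $2\mathsf d$ edges, and let $\bar\ell$ be the sum of its labels. Then

$$
|\bar\ell|\le2\mathsf dK^{5/4}\le K_+,\qquad |\omega(\xi_*)\cdot\bar\ell|\le2\mathsf d\,\delta<\gamma K_+^{-\nu}.
$$

The Diophantine condition forces $\bar\ell=0$. Using a spanning forest, we obtain $m_i\in\mathbb Z^\nu$, with $|m_i|\le\mathsf dK^{5/4}$, such that every edge $i\to j$ has label $m_i-m_j$.

In particular, $m_i\neq m_j$ implies $|\lambda_i-\lambda_j|>\delta$. So the spectral projection $\pi_m$ on the group $\{\lambda_i:m_i=m\}$ extends to the whole cube, and
$$\|\partial_\xi\pi_m\|\le C\mathsf dK^{c_1}/\delta.$$
Throughout the cube we have

$$
|\omega\cdot\ell+\lambda_i-\lambda_j|\ge\delta/2\qquad\text{if }|\ell|\le K^{5/4}\text{ and }\ell\ne m_i-m_j. \tag{3.11}
$$

**Step 4: the conjugation.** Split $Q=Q^{\le}+Q^>$ at the frequency $K^{5/4}$. Comparing the weights gives $|Q^>|_{n+1}\le(2K^{-1/4})^S|Q|_n$. Define the self-adjoint operator

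$$
Z=\sum_{|m-m'|\le K^{5/4}}e^{i(m-m')\cdot\varphi}\,\pi_m\hat Q^+(m-m')\pi_{m'} .
$$

On the range of $\mathsf E$ we solve the homological equation

$$
\partial_\omega X+[iA_n,X]+iQ^\le=iZ ,
$$

setting the resonant entries of $X$ equal to zero. In an eigenbasis of $A_n$, the complex-linear part has the divisors (3.11). The antilinear part has the divisors $\omega\cdot\ell+\lambda_i+\lambda_j$, which are controlled by (3.8).

The solution has $iX$ symmetric. Differentiating the equation in $\xi$ costs only powers of $\mathsf d$, $K^{c_1}$, $\delta^{-1}$ and $\theta_n^{-1}$. Thus $|X|_n+|Z|_n\le K^{c-3P}$. The Lie series then gives

$$
e^{-X}(\partial_\omega+iA_n+iQ)e^X=\partial_\omega+iA_n+iZ+iQ',\qquad |Q'|_{n+1}\le K^{c-6P}.
$$

Now let $V=\mathsf E^\perp+\sum_me^{im\cdot\varphi}\pi_m$. It is unitary, it commutes with $A_n$, and $|V^{\pm1}|_{n+1}\le K^c$. The operator $V^{-1}ZV$ is independent of $\varphi$. Set

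$$
\mathcal U_{n+1}=\mathcal U_ne^XV,\qquad R_{n+1}=V^{-1}Q'V,\qquad 
B_{n+1}=B_n+\sum_m(\omega\cdot m)\pi_m+V^{-1}ZV .
$$

Then (3.6) holds for $n+1$. The bounds on $\|B_{n+1}\|$ and $R_{n+1}$ are immediate for large $P$. The bound on $\mathcal U_{n+1}$ closes if its exponent is twice that lost in $e^XV$. Finally

$$
\|\partial_\xi B_{n+1}\|\le C\mathsf d^3K^{5/4}K^{c_1}K_+^{\nu+1}\le K_+^{c_1}.
$$

Every eigenvalue of $A_{n+1}$ lies within $K^{c-3P}\ll\theta_n$ of some $\lambda+\omega\cdot m$, with $\lambda$ an eigenvalue of $A_n$ and $|m|\le\mathsf dK^{5/4}$. So (3.8) at level $n$ implies (3.9) at level $n+1$. This closes the induction. ∎

### 3.4 Proof of Proposition 2.5

Fix $\xi\in\mathcal O^\varepsilon$ and a large $N$. Choose $n$ with $N^{1/3}<K_n\le N^{1/2}$. Let $\Pi^\varphi$ be the projection on $|\ell|\le N^{3/2}$. By (3.8), the operator

$$
\Gamma=\Pi^\varphi(\partial_\omega+iA_n)^{-1}
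$$

is well defined on even functions, with norm at most $N^c$. Put

$$
\|f\|_*=\|f\|_0+N^{-S/4}\|f\|_{S,N}.
$$

In what follows, the Sobolev index $r$ stays below a bound that depends only on $\nu$ and $d$. For such $r$,

$$
\|f\|_r\le N^c\|f\|_*,\qquad \|(1-\Pi_{N^{3/2}})f\|_r\le N^{c-S/4}\|f\|_* . \tag{3.12}
$$

**Definition 3.4.** An operator $B$ is *admissible* if there is an operator $B^\flat$ such that

$$
\|Bf\|_r\le N^c\|f\|_{r+c},\qquad \|(B-B^\flat)f\|_r\le N^{c-P}\|f\|_*,
$$
$$
\|B^\flat f\|_{s,N}\le C_sN^c\|f\|_{s,N}\quad\text{for all }s\in\mathbb N .
$$

It is *negligible* if we can take $B^\flat=0$. We write $\equiv$ for equality modulo negligible operators.

The last bound implies $\|B^\flat f\|_*\le N^{c+1}\|f\|_*$ for large $N$. We also have
$$B_1B_2-B_1^\flat B_2^\flat=B_1(B_2-B_2^\flat)+(B_1-B_1^\flat)B_2^\flat.$$
Hence sums and products of admissible operators are admissible, and a product with a negligible factor is negligible. Each product increases $c$ and lowers the range of $r$. This is harmless, since we form a fixed number of products.

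By Lemma B.1, every operator used below is admissible, with $(C_s)$ depending only on $A^0$.

Take $\mu_1=2P$. The functions $\mathcal F(w^\varepsilon)$ are bounded in every $H^r$, so interpolation gives $\|\mathcal F\|_r\le CN^{-P}$. Thus multiplication by $O(\mathcal F)$ is negligible. So are $1-\Pi^\varphi$, $R_n$ and $R-\mathsf E_nR\mathsf E_n$, by (3.12), (3.7) and the choice of $M$. Lemmas 3.2 and 3.3 therefore give

$$
\tilde{\mathcal L}\,T_\perp\equiv1,\qquad T_\perp=\Psi\,\mathcal U_n\Gamma\,\mathcal U_n^{-1}\Psi^{-1}. \tag{3.13}
$$

Let $f$ belong to the symmetric target space. Let $(g,f_u)$ be the image of its first two components under $\Xi$, with $g$ written in complex coordinates. Let $f_0,\dots,f_\nu$ be its scalar components. By Lemma 3.1, we must solve, modulo negligible terms,

$$
\mathcal Lz+\sum_j\hat\omega_jz_j=g,\qquad \langle\operatorname{Im}(z,z_j)\rangle=f_j,\qquad 
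\partial_\omega u=\mathcal K(q,p)+f_u-\sum_j\hat\omega_ju^j. \tag{3.14}
$$

Let $(z_j^*)$ be the basis of the range of $\mathcal P$ dual to $(z_j)$. By parity, $\operatorname{Im}(g,z_j)$ is odd in $\varphi$. Define successively

$$
\beta_j=f_j+\partial_\omega^{-1}\operatorname{Im}(g,z_j),\qquad z'=i\sum_j\beta_jz_j^*,
$$
$$
z''=\mathcal P^\perp T_\perp\mathcal P^\perp(g-\mathcal Lz'),\qquad g'=g-\mathcal L(z'+z'').
$$

Since $\mathcal P^\perp\tilde{\mathcal L}=\mathcal P^\perp\mathcal L\mathcal P^\perp$, (3.13) gives $\mathcal P^\perp g'\equiv0$. We have $\operatorname{Im}(z'+z'',z_j)=\beta_j$. So (3.1) and Lemma 3.1(iii) give $\operatorname{Im}(g',z_j)\equiv0$.

The Gram matrix of the $z_j$ is real up to $O(\mathcal F)$. Hence $g'\equiv\sum_jg_jz_j$, with the real functions $g_j=\operatorname{Re}(g',z_j^*)$. Put

$$
\hat\omega_j=\langle g_j\rangle,\qquad z=z'+z''+\sum_j(\partial_\omega^{-1}g_j)\,z_j .
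$$

By Lemma 3.1(iii), this solves the first two equations in (3.14).

Return to the coordinates $(q,p)$. These two equations are invariant under $(q,p)(\varphi)\mapsto(q,-p)(-\varphi)$. So we may replace $q$ by its even part and $p$ by its odd part. The right side of the third equation is then odd in $\varphi$, and we solve it with $\partial_\omega^{-1}$.

We have constructed an admissible $\mathcal T$ with $\mathcal F'\mathcal T\equiv1$. Let $T$ be $\mathcal T^\flat$ followed by the projection on the symmetric space. It satisfies (2.2), with $\mu$ and $(C_s)$ independent of $P$, $\gamma$ and the family $w^\varepsilon$.

If $f=\Pi_{N^{5/4}}f$, then $\|f\|_*\le C\|f\|_0$. Thus $\|(\mathcal F'T-1)f\|_0\le N^{c-P}\|f\|_0$. Since $c$ does not depend on $P$, we may fix $P\ge c+2$. ∎

## 4. Applications

In this section the numbers $L_i^{-2}$ are rationally independent, which is no restriction for $d=1$. The wave vectors $k\in\prod_i(\pi/L_i)\mathbb N_0$ then have distinct lengths. We order them by length and put $\mathrm c_k=\prod_i\cos(k_ix_i)$.

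### 4.1 Example 1: nearly flat bottoms

For $b=h$ constant, the modes are the $\mathrm c_k$, and $\Omega_k^2=|k|\tanh(h|k|)$.

**Lemma 4.1.** *For all but countably many $h>0$, the frequencies $\Omega_k$, $k\ne0$, are rationally independent. For every $h$ and every finite set $\mathcal S$ of non-zero wave vectors, the matrix $(\partial_b\Omega_k[\mathrm c_{2k'}])_{k,k'\in\mathcal S}$ is invertible.*

*Proof.* A non-trivial finite combination of the $\Omega_k(h)$ is holomorphic in $\operatorname{Re}h>0$. Let $k$ be the longest vector that occurs in it. The combination is unbounded near $h=i\pi/(2|k|)$, so it is not identically zero. It therefore has countably many zeros.

Hadamard's formula gives

$$
\partial_b\Omega_k^2[\beta]=\|\mathrm c_k\|_{L^2}^{-2}\cosh^{-2}(h|k|)\int|\nabla\mathrm c_k|^2\beta\,dx .
$$

The function $|\nabla\mathrm c_k|^2=|k|^2\mathrm c_k^2+\frac12\Delta(\mathrm c_k^2)$ is a non-zero multiple of $\mathrm c_{2k}$ plus modes with shorter wave vectors. So the matrix is triangular with non-zero diagonal. ∎

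Rational independence implies (H1) and (H3). Thus Theorem 2.3 applies, for all but countably many $h$ and every finite $\mathcal S$, to the explicit family
$$b_\xi=h+\sum_{k\in\mathcal S}\xi_k\,\mathrm c_{2k}.$$

### 4.2 Example 2: almost every bottom

Let $b_*$ be any bottom. Let $a_k>0$ decay faster than every power of $|k|$, with $\sum_ka_k<\min b_*$. Let the $g_k$ be independent random variables in $[-1,1]$ with densities, and put

$$
b=b_*+\sum_ka_kg_k\,\mathrm c_k .
$$

For a finite set $\mathcal S$ of $\nu$ positive integers, let $\varrho_\varepsilon(b,\mathcal S)$ be the proportion of actions $I\in(0,\varepsilon^2]^\nu$ for which $b$ carries a KAM wave.

**Theorem 4.2.** *For every $\mathcal S$ we have $\mathbb E\,\varrho_\varepsilon(b,\mathcal S)\to1$ as $\varepsilon\to0$. Consequently, almost surely,*

$$
\limsup_{\varepsilon\to0}\varrho_\varepsilon(b,\mathcal S)=1\qquad\text{for every finite }\mathcal S .
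$$

*Proof.* The set of pairs $(b,I)$ that admit a KAM wave is a projection of a Borel set in a Polish space. It is therefore universally measurable.

We first show that, almost surely, the $\Omega_j(b)$, $j\ge1$, are rationally independent and have linearly independent differentials. We use analytic continuation along segments, as in [PS]. Fix $J$, and fix a non-exceptional depth $h$ from Lemma 4.1.

Let $b^{(n)}$ be obtained from $b$ by replacing its first $n$ Fourier modes by the constant $h$. Then $b^{(n)}\to h$ in $C^\infty$, uniformly in the $g_k$. Along the segment from $b$ to $b^{(n)}$, the derivative of $G(0,\cdot)$ is a uniformly bounded operator. So there is $J'$, independent of the $g_k$ and of large $n$, with this property: a branch among the first $J$ eigenvalues at $b$ is among the first $J'$ at $b^{(n)}$.

By Lemma 4.1 and continuity, we can fix $n$ so large that the following holds at every $b^{(n)}$.

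- The first $J'$ frequencies are simple.
- They satisfy no non-trivial integer relation with coefficients bounded by $J$.
- Their differentials in the first $n$ modes are linearly independent.

Condition on the $g_k$ beyond the first $n$. This fixes $b^{(n)}$, and $b$ has a density in an $n$-dimensional affine space through $b^{(n)}$.

Along each ray from $b^{(n)}$ in this space, the eigenvalues and eigenfunctions can be labelled analytically [Ka, Ch. VII]. Consider the first $J'$ branches. Each of the above relations is analytic along the ray, and so is the Gram determinant of the differentials. None of them vanishes at the origin of the ray, so each has countably many zeros.

By polar coordinates, almost surely the first $J$ frequencies of $b$ satisfy no such relation, and their differentials are independent. Letting $J\to\infty$ proves the claim.

Thus, almost surely, Hypothesis 2.2 holds at $b$ for the family obtained by varying some $\nu$ of the $g_k$. There are countably many choices of these coordinates. Fix one, and freeze the others.

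The points where Hypothesis 2.2 holds are covered by countably many neighbourhoods given by Theorem 2.3. On each of them, apply Theorem 2.3 with $\mathcal J=[1/m,1]^\nu$, use Fubini's theorem, and let $m\to\infty$. This shows that $\varrho_\varepsilon\to1$ in measure there.

Dominated convergence gives $\mathbb E\varrho_\varepsilon\to1$. Fatou's lemma, applied to $1-\varrho_\varepsilon$, gives the last assertion. ∎

### 4.3 Some comments

Evenness only specifies the space on which Hypothesis 2.2 is imposed. The proof of Theorem 2.3 applies equally to all periodic functions on any flat torus.

Condition (H2) requires $\nu$ parameters. For $\nu\ge2$ our theorems therefore cover bottoms arbitrarily close to a flat one, but not the exactly flat bottom with the depth as the only parameter.

We do not claim linear stability. The maps $\mathcal U_n$ need not converge.

## 5. Proof of the result

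We fix $\mu$ and $(C_s)$ as in Proposition 2.5. By (2.2) and Sobolev embedding, there is $\mu_2$ such that, for large $N$,

$$
\|Tf\|_{\mathcal Y}\le N^{\mu_2}\|f\|_0\qquad\text{if }f=\Pi_{N^{5/4}}f. \tag{5.1}
$$

Put $\sigma=\mu_2+3$. A function of $(\xi,\varphi,x)\in\mathbb R^\nu\times\mathbb T^\nu\times\mathbb T^d$ is *$N$-banded* if its frequencies are at most $N$ in $(\varphi,x)$ and at most $N^\sigma$ in $\xi$.

### 5.1 The Newton step

Tile $\mathcal O_0$ by equal cubes whose side lies between $N^{-\sigma}/2$ and $N^{-\sigma}$. Given $w(\xi)$ and $\kappa$, call a cube *active* if

- $\|\mathcal F(w(\xi),\xi)\|_0\le N^{-\kappa}$ throughout the cube, and
- $(w(\xi),\xi)$ is $N$-good at some point of the cube.

**Proposition 5.1.** *For every integer $J$ there is $N(J)$ with the following property. Let $N\ge N(J)$ and $2\sigma\le\kappa\le J$. Let $w-w^0$ be symmetric and $N$-banded, with norm at most $1$ in $C^1(\mathbb R^\nu;\mathcal Y)$. Then there is a symmetric $N^2$-banded $\Delta$ such that*

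$$
\sup_\xi\|\Delta\|_{\mathcal Y}\le N^{\sigma-\kappa},\qquad \|\mathcal F(w+\Delta,\xi)\|_0\le N^{1-J}.
$$

*The second bound holds at every point of an active cube at distance at least $N^{-\sigma-1}$ from its boundary.*

*Proof.* Fix an active cube, and take the operator $T$ attached to one good point of it. We use this same $T$ on the whole cube. With $\Pi=\Pi_{N^{5/4}}$, define

$$
h_0=0,\qquad f_i=\mathcal F(w+h_i,\xi),\qquad h_{i+1}=h_i-T\Pi f_i .
$$

Let $\mathsf D=(N^{-1}\partial_\varphi,N^{-1}\partial_x,N^{-\sigma}\partial_\xi)$ and $t_i=i/(10J)$. We claim that for $i\le J$, uniformly on the cube,

$$
\|f_i\|_0\le(3/N)^iN^{-\kappa},\qquad \|h_i\|_{\mathcal Y}\le2N^{\mu_2-\kappa},\qquad 
\|\mathsf D^\alpha h_i\|_{\mathcal Y}\le C_{\alpha,J}N^{t_i|\alpha|}\ \text{ for all }\alpha. \tag{5.2}
$$

This is clear for $i=0$. Assume it up to some $i<J$. The second bound for $i+1$ follows from (5.1) by summation.

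Bernstein's inequality gives $\|\mathsf D^\alpha w\|_{\mathcal Y}\le C_\alpha$. Since $\mathcal F$ commutes with translations and has bounded derivatives, the chain rule gives

$$
\|\mathsf D^\alpha f_i\|_0\le C_{\alpha,J}N^{t_i|\alpha|}. \tag{5.3}
$$

As $t_i<\frac14$, it follows that $\|(1-\Pi)f_i\|_0$ is smaller than any fixed negative power of $N$.

On the segment from $w+h_i$ to $w+h_{i+1}$, the differential $\mathcal F'$ differs from its value at the good point by $O(N^{-\sigma}+N^{\mu_2-\kappa})$ in $\mathcal B(\mathcal Y,L^2)$. Using (2.3) and (5.1), we obtain

$$
\|f_{i+1}\|_0\le\|(1-\Pi)f_i\|_0+2N^{-1}\|f_i\|_0 .
$$

This gives the first bound for $i+1$.

Next, (2.2) and (5.3) give $\|\mathsf D^\alpha T\Pi f_i\|_{\mathcal Y}\le C_{\alpha,J}N^{c+t_i|\alpha|}$, with $c$ independent of $\alpha$. We also have $\|T\Pi f_i\|_{\mathcal Y}\le1$. Interpolate between order $0$ and an order $s$ with $c/s\le1/(10J)$, on the cube rescaled to unit size. This gives the third bound for $i+1$ and proves (5.2).

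Multiply $h_J$ by a cut-off in $\xi$ which is supported in the cube and equals $1$ at distance at least $N^{-\sigma-1}$ from its boundary. Sum over the active cubes. Each derivative of the sum costs at most $N^{11/10}$ in $(\varphi,x)$ and $N^{\sigma+1}$ in $\xi$.

Convolve the sum with an even mollifier whose Fourier transform equals $1$ near the origin, scaled so that the result $\Delta$ is $N^2$-banded. This changes the sum, in $\mathcal Y$, by less than any fixed negative power of $N$. Both assertions now follow from (5.2). ∎

### 5.2 Proof of Theorem 2.3: the iteration

Choose a continuous non-decreasing function $\kappa(N)\to\infty$ which grows so slowly that Proposition 5.1 applies, for large $N$, with $J=\lceil2\kappa(N^2)\rceil+1$.

Recall that $\|\mathcal F(w^0)\|_0\le C\varepsilon$. Define $N_0$ by $N_0^{-\kappa(N_0)}=C\varepsilon$. Then $N_0\to\infty$ and $N_0=\varepsilon^{-o(1)}$. Put $N_n=N_0^{2^n}$ and $\kappa_n=\kappa(N_n)$.

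Start from $w_0=w^0$, and let $w_{n+1}=w_n+\Delta_n$, where $\Delta_n$ is given by Proposition 5.1 with $N=N_n$ and $\kappa=\kappa_n$. Bernstein's inequality gives

$$
\|\Delta_n\|_{C^r(\mathbb R^\nu\times\mathbb T^\nu\times\mathbb T^d)}\le C_rN_n^{\sigma(1+2r)-\kappa_n}.
$$

Hence the hypotheses of Proposition 5.1 hold at every step. The sequence converges in $C^\infty$ to a family $w^\varepsilon$, defined for all $\xi\in\mathcal O_0$. It satisfies

$$
\|w^\varepsilon-w^0\|_{C^r}\le\varepsilon^{1-o(1)}\ \text{ for each }r,\qquad 
\|w^\varepsilon-w_n\|_{\mathcal Y}\le2N_n^{\sigma-\kappa_n}. \tag{5.4}
$$

Fix $\gamma>0$ and apply Proposition 2.5 to $w^\varepsilon$. For small $\varepsilon$ we have $N_0\ge N_\gamma$. For every $n$, remove from $\mathcal O^\varepsilon$ the points within $2N_n^{-\sigma-1}$ of the boundary of a cube of the $n$-th tiling. The removed set has measure $O(N_0^{-1})$.

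Let $\xi$ be a remaining point. We claim that its cube is active at every step.

The bound $\|\mathcal F(w_n)\|_0\le N_n^{-\kappa_n}$ holds on this cube for $n=0$. Suppose that it holds at step $n$. By (5.4),

$$
\|\mathcal F(w^\varepsilon(\xi),\xi)\|_0\le CN_n^{\sigma-\kappa_n}\le N_n^{-\mu_1}.
$$

So Proposition 2.5 provides an operator $T$ for $w^\varepsilon(\xi)$, with error $N_n^{-2}$. By (5.1) and (5.4), replacing $w^\varepsilon$ by $w_n$ adds an error of at most $CN_n^{\sigma+\mu_2-\kappa_n}\le N_n^{-2}$. Hence $(w_n(\xi),\xi)$ is $N_n$-good, and the cube is active.

The next cube containing $\xi$ has diameter at most $\sqrt\nu N_n^{-2\sigma}$. It therefore lies in the region where Proposition 5.1 gives

$$
\|\mathcal F(w_{n+1})\|_0\le N_n^{1-J}\le N_{n+1}^{-\kappa_{n+1}}.
$$

This proves the claim. Letting $n\to\infty$, we get $\mathcal F(w^\varepsilon(\xi),\xi)=0$.

Let $\mathcal O_\infty$ be the Borel set on which $\mathcal F(w^\varepsilon(\xi),\xi)=0$ and $\omega^\varepsilon(\xi)\in\bigcup_\gamma DC_\gamma$. We have shown that
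$$\limsup_{\varepsilon\to0}|\mathcal O_0\setminus\mathcal O_\infty|\le C\gamma\qquad\text{for every }\gamma>0.$$

The horizontal part of $\mathbf X$ is $O(\varepsilon)$-close to the identity in every $C^r$. So (2.1) and (5.4) show that the corresponding Eulerian solution is a KAM wave with actions $\varepsilon^2I$, with the stated error. ∎

## Appendix A. Pseudo-differential facts

The map $(x,y)\mapsto(1+y)\mathbf X(x)-y\,(x,-b(x))$ identifies the fluid domain with $\mathbb T^d\times[-1,0]$. The coefficients of the transformed Laplacian are rational functions of $\mathbf X$, $b$ and their first derivatives. Schauder theory and the implicit function theorem then give the analyticity of $\mathcal F$ stated in Section 2.3, and that of $G(0,b)$ in $b$. See also [La, App. A].

We use the following standard facts. Each construction is smooth in parameters and continuous for the Fréchet topologies of the data and of the operators.

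**(A1)** For smooth $\mathbf X$ and $b$, the operator $\mathcal G$ is classical and elliptic of order $1$. The operator $G(0,b)-|D|$ is smoothing [Ta, Ch. 7], [La, Ch. 3].

**(A2)** Inverses of invertible elliptic operators are pseudo-differential, and so are exponentials of operators of order $0$. If $\mathsf C$ is positive, classical and elliptic of order $1$, then $\mathsf C^t\in OPS^t$. Its symbol is determined by that of $\mathsf C$ modulo smoothing terms [Se].

**(A3)** Let $X\in OPS^{m'}$ be skew-adjoint, with $m'\le\frac12$. Then $e^{tX}$ is bounded on every $H^s_x$, and each derivative in a parameter loses at most half a space derivative. For $B\in OPS^m$ we have $e^{-tX}Be^{tX}-B\in OPS^{m+m'-1}$.

The first part of (A3) follows from energy estimates and Duhamel's formula. The second follows from the Lie expansion, whose $j$-th term has order $m+j(m'-1)$ and whose integral remainder is arbitrarily smoothing. See [BGMR, BBHM].

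## Appendix B. Admissible operators

**Lemma B.1.** *In the setting of Section 3.4, and for large $N$, the following operators are admissible:*

*(a) bounded families of pseudo-differential operators of order at most $c$, possibly composed with $\mathsf c$; the operators $e^{\pm X}$ of Lemma 3.2; $\mathcal U_n^{\pm1}$, $\partial_\omega$, $\partial_\omega^{-1}$, the mean in $\varphi$, and the parity projections;*

*(b) the operator $\Gamma$.*

*The constants $C_s$ depend only on $A^0$.*

*Proof.* Let $\tau_y$ be translation by $y$ in $(\varphi,x)$. Let $\rho$ be a real Schwartz function, even in each variable, such that $\hat\rho$ is supported in the unit ball and equals $1$ near $0$. For an operator $B$ put

$$
[B]=\int\rho(y)\,\tau_{y/N}B\,\tau_{-y/N}\,dy .
$$

This operator changes $|(\ell,k)|$ by at most $N$. It is therefore block tridiagonal with respect to the eigenspaces of $\Lambda$. Let $\operatorname{ad}^\alpha$ denote iterated commutators with $\partial_\varphi$ and $\partial_x$. Tridiagonality and Taylor's formula give

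$$
\|\Lambda^s[B]\Lambda^{-s}\|\le C2^s\|B\|,\qquad \|B-[B]\|\le CN^{-S}\max_{|\alpha|=S}\|\operatorname{ad}^\alpha B\|. \tag{B.1}
$$

**(a)** The parity projections commute with $\Lambda$, so we take $B^\flat=B$. Each of the other operators satisfies

$$
\|(\operatorname{ad}^\alpha B)f\|_0\le C\,\|(N+|D_{\varphi,x}|)^{c+|\alpha|/2}f\|_0,\qquad|\alpha|\le S. \tag{B.2}
$$

For $e^{\pm X}$ this is (A3), with the translations treated as parameters. For $\mathcal U_n^{\pm1}$, extended by the identity on the other parity classes, it follows from (3.7), from $K_n\le N^{1/2}$, and from the elliptic estimate
$$\|\langle D_x\rangle^j\mathsf E_n\|\le CE_n^{2j}\le CK_n^j.$$
For the remaining operators it is clear.

By the Leibniz rule, (B.2) gives

$$
\|(N+|D|)^sBf\|_0\le C\|(N+|D|)^{s+c}f\|_0,\qquad s\le S. \tag{B.3}
$$

This contains the first bound in Definition 3.4.

Let $\Pi=\Pi_{N^{3/2}}$ and $B^\flat=[\Pi B\Pi]$. By (B.2), $\|\operatorname{ad}^\alpha(\Pi B\Pi)\|\le CN^{c+3|\alpha|/4}$. So (B.1) gives the bounds on $B^\flat$, and also $\|\Pi B\Pi-B^\flat\|\le N^{c-S/4}$. Now write

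$$
B-B^\flat=(1-\Pi)B+\Pi B(1-\Pi)+(\Pi B\Pi-B^\flat).
$$

Applied to $f$, each term has $H^r$ norm at most $N^{c-S/4}\|f\|_*$. For the first term use (B.3) with $s=S-c$. For the second use (3.12). The third has its range in that of $\Pi$.

**(b)** Extend $B_n$ by zero on the other parity classes, and let $A^\flat=[A_n]$. This is a self-adjoint elliptic operator which preserves evenness.

The commutators $\operatorname{ad}^\alpha A$ have order $\frac12$, and each commutator costs a factor $K_n$ on $B_n$. Taylor's formula therefore gives

$$
\|(A_n-A^\flat)f\|_{H^r_x}\le N^{c-S/2}\|f\|_{H_x^{r+1/2}} .
$$

By (3.8) and elliptic regularity, $(\omega\cdot\ell+A_n)^{-1}$ maps $H^r_x$ to $H_x^{r+1/2}$ with norm at most $N^c$, for $|\ell|\le N^{3/2}$. A Neumann series gives the same bound for $A^\flat$. Put
$$\Gamma^\flat=\Pi^\varphi(\partial_\omega+iA^\flat)^{-1}.$$
The resolvent identity gives the required bound on $\Gamma-\Gamma^\flat$. It remains to estimate $\Gamma^\flat$ in all the norms $\|\cdot\|_{s,N}$.

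Let $\Lambda_x=1+\lfloor|k|/N\rfloor$ and $\Theta=i+N^{-1/2}A^\flat$. Since $\|B_n\|\le N^{1/2}$, we have $\|\Theta f\|\simeq\|\Lambda_x^{1/2}f\|$, with constants that depend only on $A^0$.

The operator $\Theta$ is block tridiagonal for $\Lambda_x$, and its $j$-th blocks have norm $O(j^{1/2})$. Hence $\|\Lambda_x^s\Theta\Lambda_x^{-s}-\Theta\|\le C_s$. It follows that

$$
\|\Lambda_x^{(s+1)/2}f\|\le C\|\Lambda_x^{s/2}\Theta f\|+C_s\|\Lambda_x^{s/2}f\|,\qquad 
\|\Lambda_x^{s/2}\Theta f\|\le C_s\|\Lambda_x^{(s+1)/2}f\| .
$$

Since $\|\Theta^{-1}\|\le1$, induction gives $\|\Theta^sf\|\simeq\|\Lambda_x^{s/2}f\|$ for every $s\in\mathbb N$, with constants depending only on $s$ and $A^0$.

Finally, $\Gamma^\flat$ commutes with $\Theta$ and with $\partial_\varphi$, and $\Lambda\simeq\Lambda_x+|\ell|/N$. Therefore $\|\Gamma^\flat f\|_{s,N}\le C_sN^c\|f\|_{s,N}$ for all $s$. ∎
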